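\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\p}{\partial}
\newcommand{\NI}{\noindent}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ \ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{From deformation to isotopy without gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a closed oriented $4$-manifold with $b_2^+=1$. We give a short proof
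of McDuff's theorem that a path of symplectic forms on $X$ with cohomologous
endpoints can be homotoped into a single cohomology class. The argument uses
no Seiberg--Witten theory, Gromov invariants or inflation. It combines the
Hahn--Banach theorem with the fact, proved here, that an extremal positive cycle
of negative square is a $J$-holomorphic curve.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a closed connected oriented $4$-manifold, and symplectic forms
and almost complex structures induce the given orientation. A {\bf deformation}
is a smooth path $\om_t$, $0\le t\le 1$, of symplectic forms. It is an
{\bf isotopy} if the class $[\om_t]$ is constant, in which case Moser's argument
shows that it comes from a path of diffeomorphisms. In higher dimensions a
deformation with cohomologous endpoints cannot always be replaced by an
isotopy~\cite{EX}.

McDuff~\cite{DEF} showed that it can be so replaced on a large class of
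$4$-manifolds, and Li--Liu~\cite{LL2} extended this to all $X$ with $b_2^+=1$.
The proof has three parts. Taubes's theory~\cite{TAU0,TAU} and the wall crossing
formula~\cite{KM,LL1} show that many Gromov invariants are nonzero. These
invariants yield one-parameter families of embedded curves, as in
Lalonde--McDuff~\cite{LM}. The forms $\om_t$ are then inflated along several such
families until their class is constant. The later treatments that we know of,
such as the relative version in~\cite{MO}, keep this plan.

This note dispenses with all three parts. We fix generic $\om_t$-tame structures
$J_t$ and show, one $t$ at a time, that some form in the class $[\om_0]$ tames
$J_t$. If none did, duality would produce a positive cycle of negative square.
This cycle would be a curve, hence an exceptional sphere, and $[\om_0]$ is
positive on those. Since taming is a convex condition, the forms found for the
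various $t$ can be patched together.

The main step needs some definitions. Let $J$ be an almost complex structure on
$X$, fix a Hermitian metric, and let $\PP\to X$ be the bundle of complex lines in
$TX$. We identify a line with the bivector $e\wedge Je$, where $e$ is a unit vector
in it. A $2$-form is then a function on $\PP$, and it {\bf tames} $J$ when this
function is positive. A {\bf positive cycle} is a current
$$
T(\be)=\int_\PP\be\,d\la,\qquad \la\ge 0\mbox{ a finite measure on }\PP,
$$
that vanishes on exact forms. It has a class $[T]$ in
$H_2(X,\R)\cong H^2(X,\R)$. We call $T\ne0$ {\bf extremal} if, whenever it is a sum
of two positive cycles, both are multiples of $T$. A {\bf $J$-curve} is a
nonconstant $J$-holomorphic map from a closed connected Riemann surface that is not
a multiple cover. Integration over a $J$-curve is a positive cycle. The following
converse is proved in \S2.

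\begin{lemma}[Curve Lemma]\label{curve}
An extremal positive cycle $T$ with $[T]^2<0$ is a positive multiple of a
$J$-curve.
\end{lemma}

McDuff states her theorem for manifolds that are not of {\bf simple type}. This
means that some class $A$ with $A^2\ne K\cdot A$ has nonzero Gromov invariant,
where $K$ is the canonical class. By Taubes~\cite{TAU0,TAU}, such manifolds have
$b_2^+=1$. We quote this only to match her hypothesis with ours.

\begin{theorem}\label{main}
Suppose that $b_2^+(X)=1$, as is the case when $X$ is symplectic and not of simple
type. Then every deformation $\om_t$ on $X$ with $[\om_0]=[\om_1]$ is homotopic,
through deformations from $\om_0$ to $\om_1$, to an isotopy.
\end{theorem}

The proof is in \S3. Apart from textbook material, it quotes one theorem, the
regularity of integral cycles with complex tangent planes. In dimension $4$ this
goes back to a step in Taubes's paper~\cite[\S6]{TAU}, so the earlier proof also
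rests on a result of this kind.

\subsubsection*{The taming cone}

We pass from the lemma to the theorem by a criterion of Nakai--Moishezon type.

\begin{prop}\label{cone}
Suppose that $b_2^+(X)=1$ and that the symplectic form $\om$ tames $J$. Let
$a\in H^2(X,\R)$ satisfy $a^2>0$ and $a\cdot[\om]>0$. If $a\cdot Z>0$ for every
$J$-curve $Z$ with $Z^2<0$, then $a$ contains a form that tames $J$.
\end{prop}

It also gives, without gauge theory, the existence result of
Biran~\cite{BIR} and Li--Liu~\cite{LL2} that underlies the solution of the packing
problem.

\begin{cor}
Suppose that $b_2^+(X)=1$, $a^2>0$ and $a\cdot[\om]>0$. If $a$ is positive on every
embedded $\om$-symplectic sphere of square $-1$, then $a$ contains a symplectic
form that is joined to $\om$ by a deformation.
\end{cor}
\proof
Lemma~\ref{gen} below, applied to the constant path, gives an $\om$-tame $J$ whose
negative curves are all such spheres. Join $\om$ linearly to the form given by
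Proposition~\ref{cone}.\QED

\subsubsection*{Related work}

The duality between taming forms and positive cycles is due to
Sullivan~\cite{SUL}; see also Li--Zhang~\cite{LZ}. The use of the convexity of
taming forms to compare different classes appears in McDuff~\cite{ACS}. For
integrable $J$, Lemma~\ref{curve} is a known consequence of Siu's
theorem~\cite{SIU} and the regularization of currents, and our
Proposition~\ref{cone} is modelled on the criterion of Buchdahl~\cite{BUC} and
Lamari~\cite{LAM}. Zhang~\cite{ZH} obtained such criteria for certain rational and
ruled manifolds by Seiberg--Witten theory. An almost complex version of Siu's
decomposition is discussed in~\cite[Appendix~B]{TWZZ}; we do not use it.

The closest precedent for \S2 is OpenAI's paper~\cite{OA} on Donaldson's
tamed-to-compatible question. Working with more general currents, it bounds the
angles between nearby lines by means of the intersection pairing. It then combines
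this bound with a transverse moment, by Cauchy--Schwarz, to show that the part of
the current where the density $\theta$ is positive is closed. Steps~3 and~4 below
use the same mechanism. Our version replaces heat kernels and tangent measures by a
Thom form and one variation formula, and shows that $\theta T$ itself is closed.
This is what makes the multiplicity constant and so produces a curve.

\section{Positive cycles of negative square}

We will use three known facts.

\medskip\NI
{\bf (A)} {\it Rectifiability}~\cite[Theorem~32.1]{SIM}. A closed $2$-current of
finite mass, whose mass measure $\mu$ has positive upper $2$-dimensional density
$\mu$-almost everywhere, is rectifiable with real multiplicity. The multiplicity
equals $\lim_{r\to0}\mu(B_r(x))/\pi r^2$ almost everywhere.

\medskip\NI
{\bf (B)} {\it Regularity.} A closed rectifiable $2$-current of finite mass in
$(X,J)$, with positive integer multiplicity and with oriented tangent planes that
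are almost everywhere complex lines, is a finite sum of $J$-curves. See
Rivi\`ere--Tian~\cite{RT}, whose local hypothesis on $J$ always holds in dimension
$4$ by~\cite{LEJ}, or Doan--Walpuski~\cite[\S4]{DW}.

\medskip\NI
{\bf (C)} {\it The Thom form.} Let $\nabla$ be a metric connection on $TX$, and let
$w$ be the tautological section on the total space. There is a Thom form, supported
in $|w|\le1$, of the shape
$$
\psi(|w|)\det(\nabla w)+(\mbox{terms of degree $2$ and $0$ in }\nabla w),
$$
where $\psi>0$ on $[0,1)$ and the coefficients of the other terms are bounded
horizontal forms. This is the Mathai--Quillen form~\cite[\S1.6]{BGV}, pulled back
by $w\mapsto w/\sqrt{1-|w|^2}$.

\subsection*{Proof of Lemma~\ref{curve}}

Let $\Om$ be the fundamental $2$-form of the Hermitian metric, and fix a Hermitian
connection $\nabla$. Let $\mu$ be the projection of $\la$ to $X$. Then
$T(f\Om)=\int f\,d\mu$, and so $\mu$ is the mass measure of $T$ by Wirtinger's
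inequality. Below, $0<r\le r_0$ with $r_0$ small. The positive constants $c,C$ and
those in $O(\cdot)$ do not depend on $r$ or on the points and lines considered.

For points $x,y$ at distance at most $2r$, put
$$
v=\exp_x^{-1}(y)\in T_xX,\qquad z=v/r .
$$
A line $\ell$ at $y$ determines the bivector $\xi=(\exp_x^{-1})_*\ell$ in $T_xX$.
It also determines a complex line $\ell'\subset T_xX$, by $\nabla$-parallel
transport along the geodesic. For $u\in T_xX$, let $u^\perp$ be the component of
$u$ orthogonal to $\ell'$, and write $\det$ for the volume form $\Om_x^2/2$. We
have $\det(u,u',\ell')=\Om_x(u^\perp,u'^\perp)$, and $\xi$ is the image of $\ell'$
under a linear map ${\rm id}+O(r)$. Hence, for bounded vectors $u,u'$,
$$
\det(u,u',\xi)=(1+O(r))\;\Om_x\bigl(u^\perp+O(r),\,u'^\perp+O(r)\bigr).
$$
It follows that
\begin{align}
|\det(u,u',\xi)|&\le C\,(|u^\perp|+r)(|u'^\perp|+r),\label{up}\\
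\det(u,Ju,\xi)&\ge \tfrac12|u^\perp|^2-Cr^2.\label{low}
\end{align}
Both inequalities remain true if the vectors on the left are changed by $O(r)$.

\step{Step 1: A variation formula.}
Choose a smooth nonincreasing function $\phi$ on $[0,\infty)$ that is positive on
$[0,1)$, vanishes on $[1,\infty)$ and has $\int_\C\phi(|\zeta|^2)=1$. Consider the
$2$-form $\be=\phi(|z|^2)\,\Om_x$ on the vector space $T_xX$. Regarding $z$ as a
function of $y$, define the smooth function
$$
\theta_r(x)=T(z^*\be).
$$
Since $z_*\ell=r^{-2}\xi$ and $\Om_x(\xi)=1+O(r)$,
\begin{equation}\label{dens}
\theta_r(x)=(1+O(r))\;r^{-2}\int\phi(|z|^2)\,d\mu(y).
\end{equation}
The identity $\iota_{Jz}\Om_x=-\frac12\,d|z|^2$ gives
$$
d\be=h\,\det(Jz,\cdot,\cdot,\cdot),\qquad h=-2\phi'(|z|^2)\ge0 .
$$
Now let $r$ or $x$ vary. A local unitary frame identifies $T_xX$ with $\C^2$, and
$\be$ with a fixed form. By Cartan's formula, the derivative of $z^*\be$ is
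$z^*(\iota_{\dot z}d\be)$ plus an exact form. As $T$ is closed,
\begin{equation}\label{var}
\dot\theta_r=r^{-2}\int h\,\det(Jz,\dot z,\xi)\,d\la(\ell).
\end{equation}

\step{Step 2: The density.}
First vary $r$, so that $\dot z=-z/r$. By (\ref{var}) and (\ref{low}),
\begin{equation}\label{mono}
r\,\p_r\theta_r(x)\ge A_r(x)-C\mu(B_r(x)),\qquad
A_r(x)=\frac1{2r^2}\int h\,|z^\perp|^2\,d\la(\ell).
\end{equation}
Since $\mu$ is finite, this gives $\theta_r\le C\log(1/r)$. But
$\mu(B_{r/2}(x))\le Cr^2\theta_r(x)$ by (\ref{dens}), and so
$\mu(B_r(x))\le Cr$. Substituting this in (\ref{mono}), we find
$$
\p_r\theta_r\ge A_r/r-C .
$$
Therefore the $\theta_r$ are uniformly bounded and converge pointwise, as $r\to0$,
to a bounded Borel function $\theta\ge0$. Moreover,
\begin{equation}\label{growth}
\mu(B_r(x))\le Cr^2,\qquad \int_0^{r_0}A_r(x)\,\frac{dr}r\le C .
\end{equation}
Integrate the second inequality over $x$. Because $\int_0^{r_0}dr/r$ diverges,
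there is a sequence $r_n\to0$ with
\begin{equation}\label{small}
\int A_{r_n}\,d\mu\longrightarrow0 .
\end{equation}

\step{Step 3: The self-intersection number.}
Pull back the Thom form (C) by $(x,y)\mapsto v/2r$. The result is a closed form on
$X\times X$ that is Poincar\'e dual to the diagonal, is supported in $|v|\le2r$,
and equals
$$
U_r=(2r)^{-4}\,\psi(|v|/2r)\,\det(\nabla v)+O(r^{-2}).
$$
Let $m=e\wedge Je$ be a line at $x$ and $\ell$ a line at $y$. Note that
$|e^\perp|$ depends only on $m$ and $\ell$. The map $\nabla v$ takes $e$, $Je$ and
$\ell$ to $-e+O(r)$, $-Je+O(r)$ and $\xi$. Thus (\ref{low}) gives
\begin{align*}
[T]^2&=\iint U_r(m\wedge\ell)\,d\la(m)\,d\la(\ell)\\
&\ge c\,r^{-4}\iint_{|v|\le r}|e^\perp|^2\,d\la\,d\la
\;-\;C\int r^{-2}\mu(B_{2r}(x))\,d\mu(x).
\end{align*}
By (\ref{dens}), the last integral is at most $C\int\theta_{4r}\,d\mu$, which is
bounded and tends to $C\int\theta\,d\mu$. Since $[T]^2<0$, we conclude that
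\begin{equation}\label{angle}
\int\theta\,d\mu>0\qquad\mbox{and}\qquad
r^{-4}\iint_{|v|\le r}|e^\perp|^2\,d\la\,d\la\le C .
\end{equation}

\step{Step 4: The current $\theta T$ is closed.}
Now move $x$ with unit velocity $e$, so that $\dot z=r^{-1}(-e+O(r))$. By
(\ref{var}) and (\ref{up}),
$$
|d\theta_r(e)|\le Cr^{-3}\int h\,(|z^\perp|+r)(|e^\perp|+r)\,d\la(\ell),
$$
and the same bound holds for $d\theta_r(Je)$. Let $\al$ be a $1$-form with
$|\al|\le1$. Using $T(d(\theta_r\al))=0$ and then the Cauchy--Schwarz inequality,
we get
\begin{align*}
|T(\theta_r\,d\al)|^2&=|T(d\theta_r\wedge\al)|^2\\
&\le C\left(r^{-2}\iint h\,(|z^\perp|+r)^2\,d\la\,d\la\right)
\left(r^{-4}\iint h\,(|e^\perp|+r)^2\,d\la\,d\la\right).
\end{align*}
Recall that $h$ is bounded and vanishes for $|v|\ge r$. The second factor is
therefore bounded, by (\ref{growth}) and (\ref{angle}). The first is at most
$4\int A_r\,d\mu+Cr^2$, and so tends to $0$ along the sequence (\ref{small}). By
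dominated convergence, $(\theta T)(d\al)=0$.

\step{Step 5: Conclusion.}
If $M>\sup\theta$, then $T$ is the sum of the positive cycles $(\theta/M)T$ and
$(1-\theta/M)T$. Since $T$ is extremal, $\theta T$ is a multiple of $T$. Evaluating
on the forms $f\Om$, we see that $\theta$ is constant $\mu$-almost everywhere. The
constant is positive by (\ref{angle}), and we rescale $T$ to make it $1$.

By (\ref{dens}), $\mu$ has positive density almost everywhere, so that $T$ is
rectifiable by (A). By (\ref{dens}) and the normalization of $\phi$, its
multiplicity is $\theta=1$. Its oriented tangent planes are complex lines, because
$T(\Om)$ equals the mass of $T$. Hence $T$ is a sum of $J$-curves by (B). Being
extremal, it is a multiple of one of them.\QED

\section{Manifolds with $b_2^+=1$}

The hypothesis $b_2^+=1$ enters only through the fact that the intersection form
is negative definite on the orthogonal complement of any class of positive square.
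By Cauchy--Schwarz, this implies the {\bf light cone lemma}: if $a^2>0$ and
$b^2\ge0$, and both $a$ and $b$ pair positively with $[\om]$, then $a\cdot b>0$.

\subsection*{Proof of Proposition~\ref{cone}}

Let $\al$ be a closed form in the class $a$, and suppose that no form $\al+d\eta$
tames $J$. These forms make up an affine subspace of $C^0(\PP)$ that misses the
open convex cone of positive functions. By the Hahn--Banach theorem, there is a
nonzero measure $\la\ge0$ with $\int(\al+d\eta)\,d\la\le0$ for all $\eta$. Since
$\eta$ can be multiplied by any real number, $\la$ defines a positive cycle, on
which $a\le0$.

The function $\om$ has a positive lower bound on $\PP$. Hence the set $\Ss$ of
positive cycles with $T(\om)=1$ is convex and weakly compact, and it contains a
positive multiple of the cycle just found. By the Krein--Milman theorem, the linear
function $a\cdot[T]$ attains its minimum on $\Ss$ at an extreme point $T$. This $T$
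is an extremal positive cycle with
$$
a\cdot[T]\le0,\qquad [\om]\cdot[T]=1 .
$$
The light cone lemma now forces $[T]^2<0$. By Lemma~\ref{curve}, $T$ is a positive
multiple of a $J$-curve $Z$. Then $Z^2<0$ and $a\cdot Z\le0$, contrary to
hypothesis.\QED

\subsection*{Negative curves along a generic path}

The next lemma is well known; compare~\cite{RR}. We recall how it follows from the
basic properties of $J$-curves, all of which can be found
in~\cite[Chapter~2]{WEN}.

\begin{lemma}\label{gen}
For any deformation $\om_t$ there is a smooth path $J_t$ of $\om_t$-tame almost
complex structures with the following property. Every $J_t$-curve $Z$ with $Z^2<0$
is an embedded sphere of square $-1$, and $[\om_0]\cdot Z>0$.
\end{lemma}
\proof
For a generic path $J_t$, the transversality theorem says that every $J_t$-curve
$Z$ of genus $g$ has index $2(c_1(Z)+g-1)\ge-1$. The index is even, so
$c_1(Z)\ge1-g$. The adjunction inequality then gives
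$$
Z^2\ge c_1(Z)+2g-2\ge g-1,
$$
where the first inequality is an equality exactly when $Z$ is embedded. Thus
$Z^2<0$ implies that $Z$ is an embedded sphere with $Z^2=-1$ and $c_1(Z)=1$.

Consider the set of $s\in[0,1]$ for which the class $[Z]$ contains a $J_s$-curve,
which is necessarily such a sphere. This set is open, because an embedded sphere
with $c_1\ge1$ is automatically regular. It is also closed. Indeed, by Gromov
compactness a limit of these spheres is a union of $J_s$-spheres, possibly multiply
covered, of total class $[Z]$. Each has $c_1\ge1$, so there is only one and it is
simply covered. The set therefore contains $0$, and $[\om_0]\cdot Z>0$.\QED

\subsection*{Proof of Theorem~\ref{main}}

Put $a=[\om_0]=[\om_1]$, and choose $J_t$ as in Lemma~\ref{gen}. The classes $a$
and $[\om_t]$ have positive square, so they are never orthogonal. By continuity,
$a\cdot[\om_t]>0$ for all $t$. Proposition~\ref{cone} therefore gives, for each
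$t$, a form $\si_t$ in the class $a$ that tames $J_t$. We take $\si_0=\om_0$ and
$\si_1=\om_1$. The $\si_t$ need not depend continuously on $t$.

The form $\si_t$ tames $J_s$ for all $s$ in an open neighborhood $I_t$ of $t$ in
$[0,1]$. Shrink these neighborhoods so that only $I_0$ contains $0$ and only $I_1$
contains $1$. Choose a finite subcover $I_{t_i}$ and a subordinate smooth partition
of unity $\rho_i$, and set
$$
\om_t'=\sum_i\rho_i(t)\,\si_{t_i}.
$$
This is a smooth path of closed forms in the class $a$ from $\om_0$ to $\om_1$, and
$\om_t'$ tames $J_t$. The closed forms
$$
(1-s)\,\om_t+s\,\om_t',\qquad 0\le s\le1,
$$
also tame $J_t$, and so are symplectic. They give a homotopy with fixed endpoints
from $\om_t$ to the isotopy $\om_t'$.\QED

\begin{remark}\rm
The class $[\om_0]$ need not be rational at any point, and $b_1(X)$ plays no role.
The only curves that we follow as $t$ varies are the exceptional spheres.
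\end{remark}

\end{document}
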